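\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\NN}{\mathcal N}
\newcommand{\BB}{\mathcal B}
\newcommand{\DD}{\mathcal D}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\pp}{\mathsf p}
\newcommand{\sa}{\mathsf a}
\newcommand{\sk}{\mathsf k}
\newcommand{\bx}{\mathbf x}
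\newcommand{\by}{\mathbf y}
\newcommand{\one}{\mathbf 1}
\newcommand{\hs}{\mathrm{hs}}

\begin{document}

\title[Mesoscopic CLT for arbitrarily deformed Wigner matrices]{Central limit theorem for mesoscopic eigenvalue statistics of arbitrarily deformed Wigner matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X=H+A$, where $H$ is a real symmetric or complex Hermitian Wigner matrix with four moments and $A$ is an arbitrary deterministic matrix in the same symmetry class. We prove a central limit theorem, with explicit bias and variance, for the linear eigenvalue statistics of $X$ at every energy and on every scale above the local eigenvalue spacing. No $N^\epsilon$ margin is needed, and nothing is assumed about the norm, the eigenvectors or the spectrum of $A$. The test functions have one derivative in a Besov sense. We show that neither the range of scales nor this order of smoothness can be improved. The main input is a local law without any loss, uniform in $A$ and in the spectral parameter.
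\end{abstract}

\maketitle

\section{Introduction}

\subsection{Linear eigenvalue statistics of Wigner matrices}
Let $\lambda_1,\dots,\lambda_N$ be the eigenvalues of a Wigner matrix. For a smooth function $g$, the sum
\begin{equation}\label{eq:stat}
\sum_{i=1}^N g\Big(\frac{\lambda_i-E_0}{\eta_0}\Big)
\end{equation}
has Gaussian fluctuations of order one. On the global scale $\eta_0=1$ this holds under a fourth moment condition \cite{LP}, while heavier tails produce larger fluctuations \cite{BGM}. Mesoscopic scales $\eta_0\to0$ were first considered by Boutet de Monvel and Khorunzhy \cite{BK}. He and Knowles \cite{HK} reached $\eta_0\ge N^{-1+\epsilon}$ in the bulk; see also \cite{LS}. Rough test functions were studied on the global scale in \cite{SW,LS2}.

\subsection{Deformed Wigner matrices}
The eigenvalues of $X=H+A$ are distributed approximately according to the free convolution $\mu_{fc}$ of the semicircle law with the spectral measure of $A$ \cite{Pa}. Global central limit theorems (CLTs) for diagonal $A$ are proved in \cite{JL,DF}, and polynomials in complex Wigner matrices and general deterministic matrices are treated in \cite{MMPS}. For Gaussian $H$, mesoscopic CLTs were obtained in \cite{DJ,HL,AH} under local regularity assumptions on $A$.

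Our starting point is the theorem of Li, Schnelli and Xu \cite{LSX}. It gives the mesoscopic CLT in the bulk and at the edges when $A$ is diagonal and bounded, $\mu_{fc}$ has one cut with square root edges, the entries have sub-exponential tails and $g\in C^2_c$. That paper also raises the question of other edge behaviours. Riabov later treated Wigner-type matrices in the bulk \cite{R1} and at edges and cusps \cite{R2}, assuming that the solution of the Dyson equation is bounded. Erd\H{o}s and Lee \cite{EL} treat correlated matrices with a bounded, not necessarily diagonal, expectation in the bulk. These works assume that all moments are finite and that $\eta_0$ exceeds the eigenvalue spacing by a factor $N^\epsilon$. For general $A$, Cipolloni, Erd\H{o}s and Henheik \cite{CEH} recently proved a local law, again with all moments and up to factors $N^\epsilon$.

In this paper we remove these restrictions for deformed Wigner matrices. Theorem~\ref{thm:clt} gives the CLT for every $A$, every $E_0$ and every $\eta_0$ such that a single parameter $n$, essentially the expected number of eigenvalues in the window, tends to infinity. Four moments suffice. In the bulk the range is $N\eta_0\to\infty$. At singular points we obtain a continuous family of limit laws, of which the regular edge and the cusp are two members.

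\subsection{Method and related work}
Since $n$ may diverge arbitrarily slowly, no estimate may lose a factor that grows with $N$. We therefore first prove that $\eta(\Tr G(z)-Nm(z))$ has bounded moments, uniformly in $A$ and $z$. For $A=0$, bounds without the $N^\epsilon$ loss go back to Cacciapuoti, Maltsev and Schlein \cite{CMS}; see \cite{GNT} for the fourth moment condition.

We combine the method of characteristics \cite{Pa,HL,vSW} with a Green function comparison. This is the zigzag strategy of \cite{CES}, which is also used in \cite{CEH}. Matching three moments with a Gaussian divisible ensemble comes from \cite{EYY}, the self-consistent comparison by Bernoulli interpolation from \cite{KY}, and the decomposition of test functions into Poisson kernels from \cite{SW}. We add two ingredients. The first is a Lyapunov function that closes the estimate along one characteristic with no logarithmic loss (Lemma~\ref{lem:flow}). The second is a one-sided comparison in weighted norms, which needs neither a union bound nor more than four moments (Section~\ref{sec:comp}).

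\subsection{Structure of this paper}
The results are stated in Section~\ref{sec:results}. Section~\ref{sec:reduction} reduces the CLT to a statement on resolvents, and Section~\ref{sec:prelim} collects deterministic facts. We treat a reference ensemble in Section~\ref{sec:flow} and pass to general entries in Section~\ref{sec:comp}. The limiting variances and biases are computed in Section~\ref{sec:limits}. The appendix contains the counterexamples.

\subsection{Notation}
We write $\C^+$ for the upper half-plane and $e_a$ for the standard basis vectors. For a matrix $B$ we set $\la B\ra=N^{-1}\Tr B$, $|B|^2=B^*B$, $\|B\|_\hs^2=\Tr|B|^2$ and $B_{\bx\by}=\bx^*B\by$. The norm in $L^p(\P)$ is $\|\cdot\|_p$. Constants $c,C$ never depend on $N$, $A$ or the spectral parameter. They may depend on $C_0$ below and on parameters declared fixed, such as $p$.

\section{Model and main results}\label{sec:results}

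\subsection{Model and assumptions}
Let $\beta=1$ in the real symmetric case and $\beta=2$ in the complex Hermitian case, and put $\sigma=2/\beta-1$. Let $E_\alpha$ run through the \emph{diagonal} matrices $e_ce_c^*$ and the \emph{off-diagonal} matrices $e_ce_d^*+e_de_c^*$, $c<d$. For $\beta=2$ we also include the off-diagonal matrices $\ii(e_ce_d^*-e_de_c^*)$. We set $S_\alpha=\{c\}$ and $k_\alpha=2$ in the diagonal case, and $S_\alpha=\{c,d\}$ and $k_\alpha=4$ otherwise.

\begin{assumption}\label{ass}
We have $H=N^{-1/2}\sum_\alpha\xi_\alpha E_\alpha$, where:
\begin{enumerate}
\item the $\xi_\alpha$ are independent, real and centered, and $\E\xi_\alpha^2=1/\beta$ for off-diagonal $\alpha$;
\item $\E|\xi_\alpha|^{k_\alpha}\le C_0$ for all $\alpha$ and $N$;
\item the variables $|\xi_\alpha|^{k_\alpha}$ are uniformly integrable in $\alpha$ and $N$.
\end{enumerate}
\end{assumption}

If the entries have fixed laws, (2) and (3) ask only for four moments off the diagonal and two on it. We put $\kappa_\alpha=\E\xi_\alpha^2-2/\beta$ for diagonal $\alpha$ and $\kappa_\alpha=\E\xi_\alpha^4-3/\beta^2$ otherwise.

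Let $A=A_N$ be any deterministic Hermitian matrix, real if $\beta=1$. Set $X=H+A$, $G(z)=(X-z)^{-1}$ and $m_A(\omega)=\la(A-\omega)^{-1}\ra$. By \cite{Pa,Bi}, for $z\in\C^+$ the equation $m=m_A(z+m)$ has a unique solution $m(z)\in\C^+$. It is the Stieltjes transform of the probability measure $\mu_{fc}$, which has the continuous density $\rho(E)=\pi^{-1}\Im m(E+\ii0)$. For $z=E+\ii\eta\in\C^+$ define
\begin{equation}
\omega(z)=z+m(z),\qquad M(z)=(A-\omega(z))^{-1},\qquad n(z)=N\eta\Im\omega(z).
\end{equation}
We extend $m,\omega,M$ to the lower half-plane by reflection. Note that $n(z)=N\eta\Im m(z)+N\eta^2$, and that the first term counts the eigenvalues within distance $\eta$ of $E$ with a Cauchy weight. It is of order $N\eta$ in the bulk, $N\eta^{3/2}$ at a regular edge and $N\eta^{4/3}$ at a cusp.

\subsection{Local law}

\begin{theorem}\label{thm:ll}
Under Assumption~\ref{ass}(1)--(2), for every $p\ge1$ there is a constant $C=C(p,C_0)$ such that for all $N$, all $A$ and all $z=E+\ii\eta\in\C^+$,
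\[
\big\|\la G(z)\ra-m(z)\big\|_p\le\frac{C}{N\eta}.
\]
\end{theorem}

\subsection{Main results}
Let $f:\R\to\R$ be continuous and vanish at infinity, and let $u(E,y)=P_y*f(E)$ be its Poisson extension. Put
\[
\dd\nu_f(E+\ii y)=\frac4\pi\,\partial_y^2u(E,y)\,\dd E\,\dd y,\qquad \|f\|_\BB=|\nu_f|(\C^+).
\]
The functions with $\|f\|_\BB<\infty$ form the Besov space $\BB=\dot B^1_{1,1}$; see \cite[Ch.~V]{St}. It contains $C_c^2$ and all compactly supported functions in $H^s$, $s>1$. Its norm is invariant under translations and dilations. For $f\in\BB$ set
\[
\ell_f[h]=\int_{\C^+}\frac{\Im z}{2\ii}\big(h(z)-h(\bar z)\big)\,\dd\nu_f(z).
\]
We have $f(x)=\int_0^\infty s\,\partial_s^2u(x,s)\,\dd s$ and $(\partial_y^2u)(\cdot,2y)=P_y*\partial_y^2u(\cdot,y)$. Substituting $s=2y$ gives $f(x)=\ell_f[(x-\cdot)^{-1}]$. Hence
\begin{equation}\label{eq:rep}
\NN(f):=\Tr f(X)-N\int f\rho\,\dd x=\ell_f[Y],\qquad Y(z):=\Tr G(z)-Nm(z),
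\end{equation}
and Theorem~\ref{thm:ll} yields $\|\NN(f)\|_p\le C\|f\|_\BB$.

For a matrix $B$ let $t_\alpha[B]=\Tr BE_\alpha$ and $d_\alpha[B]=\prod_{c\in S_\alpha}B_{cc}$. Writing $t_\alpha(z)$ and $d_\alpha(z)$ when $B=M(z)$, we define $I(z,w)=\la M(z)M(w)\ra$ and
\begin{align}
\Gamma(z,w)&=\sum_\alpha\frac{\kappa_\alpha}{N^{k_\alpha/2}}d_\alpha(z)d_\alpha(w)-\sum_{\alpha\text{ off-diag.}}\frac{\E\xi_\alpha^3}{N^{3/2}}\big(t_\alpha(z)d_\alpha(w)+t_\alpha(w)d_\alpha(z)\big),\label{eq:Gamma}\\
K(z,w)&=\partial_z\partial_w\Big(-\frac2\beta\log(1-I(z,w))+\Gamma(z,w)\Big),\label{eq:K}\\
b(z)&=\frac12\frac{\dd}{\dd z}\Big(-\sigma\log(1-I(z,z))+\Gamma(z,z)\Big).\label{eq:b}
\end{align}
The bias and the variance are $B(f)=\ell_f[b]$ and $V(f)=(\ell_f\otimes\ell_f)[K]$.

From now on $E_0\in\R$ and $\eta_0>0$ may depend on $N$ in any way. We fix $g\in\BB$ and set
\[
z_0=E_0+\ii\eta_0,\qquad f(x)=g\Big(\frac{x-E_0}{\eta_0}\Big).
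\]

\begin{theorem}[CLT for an arbitrary deformation]\label{thm:clt}
Let Assumption~\ref{ass} hold and suppose that $n(z_0)\to\infty$. Then $B(f)$ and $V(f)$ are bounded, and for every $\lambda\in\R$,
\[
\E e^{\ii\lambda\NN(f)}=\exp\Big(\ii\lambda B(f)-\frac{\lambda^2}2V(f)\Big)+o(1).
\]
Moreover $\E\NN(f)=B(f)+o(1)$ and $\operatorname{Var}\NN(f)=V(f)+o(1)$. In particular, if $\liminf V(f)>0$, then $(\NN(f)-B(f))/\sqrt{V(f)}$ converges in distribution to a standard Gaussian.
\end{theorem}

For diagonal $A$ the second sum in \eqref{eq:Gamma} vanishes, and $K$ is the kernel of \cite{LSX} up to negligible terms. To describe the limits, we introduce the local profile
\[
\varpi_N(w)=\frac{\omega(E_0+\eta_0w)-\Re\omega(z_0)}{\Im\omega(z_0)}.
\]
It is an injective holomorphic self-map of $\C^+$ that fixes $\ii$. Along subsequences it therefore converges locally uniformly to a function $\varpi$, which is either constant or injective.

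\begin{theorem}[Mesoscopic CLT in the bulk]\label{thm:bulk}
In the setting of Theorem~\ref{thm:clt}, suppose that $\varpi_N\to\ii$. Then $\NN(f)$ converges in distribution to a centered Gaussian with variance
\[
\frac1{\beta\pi}\int_\R|\xi||\hat g(\xi)|^2\,\dd\xi,\qquad \hat g(\xi)=(2\pi)^{-1/2}\int g(x)e^{-\ii\xi x}\,\dd x.
\]
The conditions $n(z_0)\to\infty$ and $\varpi_N\to\ii$ hold whenever $\rho(E_0)\ge c>0$, $\eta_0\to0$ and $N\eta_0\to\infty$.
\end{theorem}

\begin{theorem}[Mesoscopic CLT at singular points]\label{thm:sing}
In the setting of Theorem~\ref{thm:clt}, suppose that $\eta_0/\Im\omega(z_0)\to0$ and that $\varpi_N\to\varpi$ with $\varpi$ non-constant. Extend $\varpi$ by reflection. Then $\NN(f)$ converges in distribution to a Gaussian with mean $\ell_g[b_\varpi]$ and variance $(\ell_g\otimes\ell_g)[K_\varpi]$, where
\[
b_\varpi=\frac\sigma2\frac{\varpi''}{\varpi'},\qquad K_\varpi(w,\tilde w)=\frac2\beta\Big(\frac{\varpi'(w)\varpi'(\tilde w)}{(\varpi(w)-\varpi(\tilde w))^2}-\frac1{(w-\tilde w)^2}\Big).
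\]
If $\varpi(w)=c_1+c_2w^\gamma$ on $\C^+$, the mean is $\sigma\frac{1-\gamma}2g(0)$. Every $\gamma\in(\frac13,1)$ occurs for some bounded diagonal $A$, on all scales with $\eta_0\to0$ and $N\eta_0^{1+\gamma}\to\infty$.
\end{theorem}

The exponents $\gamma=\frac12$ and $\gamma=\frac13$ give the edge bias $\sigma g(0)/4$ of \cite{LSX} and the cusp bias $\sigma g(0)/3$ of \cite{R2}. Our last result concerns sharpness.

\begin{proposition}\label{prop:sharp}
\begin{enumerate}
\item If $n(z_0)$ is bounded and $0\le g\in C_c(\R)$, then $\NN(f)$ has no non-degenerate Gaussian limit.
\item There are $H$, $A$, $z_0$ as in Theorem~\ref{thm:clt} and a compactly supported function $g$, lying in $C^s\cap H^s$ for every $s<1$, such that $\NN(f)\to\infty$ in probability along a subsequence.
\end{enumerate}
\end{proposition}

\noindent\emph{Remark.} Since $A$ need not be bounded, rescaling extends all results to $A+\lambda H$ with any coupling $\lambda=\lambda_N>0$. Two questions are not settled here. If $V(f)\to0$, Theorem~\ref{thm:clt} says only that $\NN(f)-B(f)\to0$, and we do not study a finer normalization. Also, Proposition~\ref{prop:sharp}(2) concerns centering by $\rho$. It does not exclude rougher test functions when one centers by the exact expectation, or when $A=0$ as in \cite{LS2}.

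\section{Proof of Theorem \ref{thm:clt}}\label{sec:reduction}

We deduce the theorem from Theorem~\ref{thm:ll} and the following proposition. Both are proved in Section~\ref{sec:comp}.

\begin{proposition}\label{prop:res}
Fix a finite family of pairs $(w_j,c_j)\in(\C\setminus\R)\times\C$ that is invariant under complex conjugation. Put $z^j=E_0+\eta_0w_j$ and $\ell[h]=\eta_0\sum_jc_jh(z^j)$, so that $\ell[Y]$ is real. Under the assumptions of Theorem~\ref{thm:clt},
\[
\E e^{\ii\ell[Y]}=\exp\Big(\ii\ell[b]-\frac12(\ell\otimes\ell)[K]\Big)+o(1).
\]
\end{proposition}

The equation for $m$ gives $\la|M|^2\ra=\Im m/\Im\omega<1$. By Cauchy--Schwarz, $|\Gamma|\le C$ and $|I|<1$. Thus $\log(1-I)$ is holomorphic with bounded imaginary part, and Cauchy's estimates give
\begin{equation}\label{eq:Kbound}
|b(z)|\le\frac C{|\Im z|},\qquad|K(z,w)|\le\frac C{|\Im z||\Im w|}.
\end{equation}
This shows that $B(f)$ and $V(f)$ are bounded.

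The measure $\nu_f$ is the image of $\nu_g$ under $w\mapsto E_0+\eta_0w$. By Theorem~\ref{thm:ll}, \eqref{eq:Kbound} and Cauchy's formula, the rescaled integrands of $\NN(f)$, $B(f)$ and $V(f)$ are bounded, and they are Lipschitz on compact subsets of $\C^+$. Both statements are uniform in $N$, and for $\NN(f)$ they hold in $L^2(\P)$. Given $\epsilon>0$, we may therefore replace $\nu_g$ by a finitely supported real measure, independent of $N$, and change all three quantities by at most $\epsilon$. For this measure Proposition~\ref{prop:res} applies. Letting $\epsilon\to0$ gives the claim on the characteristic function. The claims on the mean and the variance follow by passing to subsequences, because $\|\NN(f)\|_4\le C$.\qed

\section{Properties of the free convolution and the Green function}\label{sec:prelim}

\subsection{Characteristics}
For $t\in[0,1]$ let $m_t(z)$ be the Stieltjes transform that solves $m_t=m_A(z+tm_t)$. Put
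\[
\omega_t(z)=z+tm_t(z),\quad M_t=(A-\omega_t)^{-1},\quad n_t(z)=N\Im z\Im\omega_t(z),\quad\DD_t=\{z\in\C^+:\la|M_t(z)|^2\ra\le2\}.
\]
Then $\DD_1=\C^+$. Given $\omega\in\C^+$, write $v=\Im\omega$ and $M=(A-\omega)^{-1}$, and define
\[
\zeta_t(\omega)=\omega-tm_A(\omega),\qquad y_t=\Im\zeta_t=v\big(1-t\la|M|^2\ra\big).
\]
As long as $y_t>0$, uniqueness gives $\omega_t(\zeta_t)=\omega$ and $m_t(\zeta_t)=m_A(\omega)$. Since $|m_A'|\le\la|M|^2\ra$, the derivative $\zeta_t'=1-tm_A'$ satisfies $|\zeta_t'|\ge y_t/v$ and $|\zeta_s'-\zeta_t'|\le(y_s-y_t)/v$ for $s\le t$. Therefore
\begin{equation}\label{eq:zeta}
|\zeta_s'|/|\zeta_t'|\le y_s/y_t,\qquad s\le t.
\end{equation}
As $y_t$ is affine in $t$, for $T\le1$ with $y_T>0$ we also have
\begin{equation}\label{eq:int}
\int_0^T\frac{\dd t}{Ny_t^2}\le\frac1{Nvy_T},\qquad\int_0^T\frac{\sqrt{Nvy_t}}{Ny_t^2}\,\dd t\le\frac2{\sqrt{Nvy_T}}.
\end{equation}

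We will often use the Ward identity $\|G\bx\|^2=\|G^*\bx\|^2=\Im G_{\bx\bx}/\Im z$ and Harnack's inequality. By the latter, $\Im m_t$, $\Im\omega_t$ and $\Im(M_t)_{aa}$ change by bounded factors over bounded hyperbolic distances. The factor is at most $11/9$ on the disc of radius $\Im z/10$ around $z$. In particular this disc lies in $\DD_t$ if $\la|M_t(z)|^2\ra\le1$.

\subsection{Properties of the Green function}

\begin{lemma}\label{lem:tail}
Let $G$ be the resolvent of any random Hermitian matrix, and let $Z(z)=\Im z\,(\Tr G(z)-Nm_t(z))$. If $\E\min(|Z(z)|,n_t(z))^{2p}\le C_1$ on $\DD_t$, then $\|Z(z)\|_p\le C(p,C_1)$ on $\DD_t$.
\end{lemma}

\begin{proof}
Let $z=E+\ii\eta\in\DD_t$ and $z'=E+\ii\eta'$ with $\eta'\ge\eta$. The function $\Im m_t/\eta$ decreases in $\eta$ and $\eta\Im m_t$ increases. Hence $z'\in\DD_t$, and $n_t(z')$ increases continuously to infinity. For real $x$ we have $\eta|(x-z)^{-1}-(x-z')^{-1}|\le\eta'\Im(x-z')^{-1}$. Thus
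\[
|Z(z)|\le2|Z(z')|+2N\eta'\Im m_t(z')\le2|Z(z')|+4n_t(z').
\]
For $\lambda>n_t(z)$ choose $z'$ with $n_t(z')=\lambda$. This gives $\P(|Z(z)|>6\lambda)\le C_1\lambda^{-2p}$. For $\lambda\le n_t(z)$ the same bound is Markov's inequality.
\end{proof}

\begin{lemma}\label{lem:id}
Let $B$ be the resolvent of a Hermitian matrix at a point with imaginary part $y>0$. Put $\sa=\la|B|^2\ra-\la B^2\ra$ and $q=y^2\la|B|^4\ra$. Then $\Re\sa=2q$ and $|y\la B^3\ra-\ii\sa/2|\le2q$.
\end{lemma}

\begin{proof}
We use $B-B^*=2\ii yBB^*$. It gives $\Re\sa=2\la(\Im B)^2\ra=2q$ and $\sa=-2\ii y\la B^2B^*\ra$. It also gives $y\la B^3\ra=y\la B^2B^*\ra+2\ii y^2\la B^3B^*\ra$.
\end{proof}

Next let $\ell[h]=\sum_ja_jh(z^j)$ be a finite sum with $|a_j|\le C|\Im z^j|$, and put $\ell'[h]=-\ell[\partial_zh]$. By Cauchy's formula, $\ell'$ is integration against a measure of bounded total variation on the circles $|z-z^j|=|\Im z^j|/10$. We call these the \emph{circles of $\ell$}. For a holomorphic matrix function $B$, with $t_\alpha=t_\alpha[B]$ and $d_\alpha=d_\alpha[B]$, define
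\[
\Theta_\alpha[B]=-\frac\ii2\ell'[d_\alpha^2]-\frac12\ell'[d_\alpha]^2,\qquad\Theta^{(3)}_\alpha[B]=\ii\ell'[t_\alpha d_\alpha]+\ell'[t_\alpha]\ell'[d_\alpha].
\]
Directly from \eqref{eq:Gamma}, the contribution of $\Gamma$ to $\ii\ell[b]-\frac12(\ell\otimes\ell)[K]$ equals
\begin{equation}\label{eq:nonG}
\sum_\alpha\frac{\kappa_\alpha}{N^{k_\alpha/2}}\Theta_\alpha[M]+\sum_{\alpha\text{ off-diag.}}\frac{\E\xi_\alpha^3}{N^{3/2}}\Theta^{(3)}_\alpha[M].
\end{equation}

\begin{lemma}\label{lem:taylor}
Expand $\exp\big(\ii\ell[\Tr(X+sE_\alpha-z)^{-1}-\Tr G(z)]\big)$ in powers of $s$. The coefficient of $s^j$ is a finite sum of integrals, over the circles of $\ell$, of monomials of degree $j$ in the entries $G_{ab}$, $a,b\in S_\alpha$. For diagonal $\alpha$, the coefficient of $s^2$ is $\Theta_\alpha[G]$. For off-diagonal $\alpha$:
\begin{enumerate}
\item each index in $S_\alpha$ occurs $j$ times in each monomial;
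\item the coefficient of $s^3$ is $\Theta^{(3)}_\alpha[G]$, up to monomials with three off-diagonal entries;
\item the coefficient of $s^4$ is $\Theta_\alpha[G]$, up to monomials with at least two off-diagonal entries.
\end{enumerate}
\end{lemma}

\begin{proof}
The exponent is $\ii\ell'[\log\det(1+sGE_\alpha)]$. The determinant is $1+sG_{cc}$ in the diagonal case and $1+st_\alpha-s^2(d_\alpha-G_{cd}G_{dc})$ otherwise. In the latter case, modulo products of two off-diagonal entries, its logarithm is $st_\alpha-s^2d_\alpha+s^3t_\alpha d_\alpha-s^4d_\alpha^2/2+O(s^5)$. Now expand the exponential. By (1), the number of off-diagonal entries in a monomial has the parity of $j$.
\end{proof}

\section{The reference ensemble}\label{sec:flow}

We define $H_t=N^{-1/2}\sum_\alpha\xi_\alpha(t)E_\alpha$ for $t\in[0,1]$, with independent coordinates started at zero. Let $\varsigma_\alpha=2/\beta$ for diagonal $\alpha$ and $\varsigma_\alpha=1/\beta$ otherwise. For off-diagonal $\alpha$ put $J_\alpha=4\beta\,\E\xi_\alpha^3$, so that $|J_\alpha|\le C$. If $J_\alpha\ne0$, then on $[0,\frac14]$ the process $\xi_\alpha(t)$ is a compensated Poisson process with jumps $J_\alpha$ and rate $\varsigma_\alpha/J_\alpha^2$. In all other cases, and for $t\ge\frac14$, it moves as a Brownian motion with variance $\varsigma_\alpha$ per unit time.

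The matrix $\tilde H=H_1$ has entries $\tilde\xi_\alpha$ with all moments bounded. Off the diagonal, their first three moments agree with those of $\xi_\alpha$. The corresponding $\tilde\kappa_\alpha$ equals $J_\alpha^2/(4\beta)$ off the diagonal and $0$ on it.

Let $\partial_\alpha$ be the derivative in the direction $E_\alpha$. The generator of $X_t=A+H_t$ is $L+\one_{t\le1/4}L^J$, where $L=\frac1{2N}\sum_\alpha\varsigma_\alpha\partial_\alpha^2$ and
\begin{equation}\label{eq:LJ}
L^J\Phi=\sum_{\alpha:\,J_\alpha\neq0}\frac{\varsigma_\alpha}{J_\alpha^2}\Big(\Phi\big(X+J_\alpha N^{-1/2}E_\alpha\big)-\sum_{j=0}^2\frac{J_\alpha^j}{j!N^{j/2}}\partial_\alpha^j\Phi(X)\Big).
\end{equation}
Put $\QQ(\Phi,\Psi)=N^{-1}\sum_\alpha\varsigma_\alpha\partial_\alpha\Phi\,\partial_\alpha\Psi$. Then $\QQ(\Tr f_1(X),\Tr f_2(X))=\frac2\beta\la f_1'(X)f_2'(X)\ra$. From $\sum_\alpha\varsigma_\alpha E_\alpha BE_\alpha=\Tr B+\sigma B^{\mathsf T}$ we get $LG=\la G\ra G^2+\sigma N^{-1}G^3$.

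In this section $G_t(z)=(X_t-z)^{-1}$, $Y_t(z)=\Tr G_t(z)-Nm_t(z)$ and $D=\partial_t+L$. Along a characteristic, with $G=G_t(\zeta_t)$ and $Y=Y_t(\zeta_t)$, we obtain
\begin{equation}\label{eq:DG}
DG=\frac YNG^2+\frac\sigma NG^3,\qquad DY=\la G^2\ra Y+\sigma\la G^3\ra.
\end{equation}

\subsection{Local law}

\begin{lemma}\label{lem:flow}
Let $T\in[0,1]$, $z\in\DD_T$, $n=n_T(z)$ and $p\ge2$. Then $\|Y_T(z)\|_p\le C/\Im z$. Moreover there is an event $\Omega$, depending only on $T$ and $z$, such that for $n\ge n_0(p)$ we have $\P(\Omega^c)\le Cn^{-p}$ and, with $M=M_T(z)$ and for all deterministic $\bx,\by$,
\begin{equation}\label{eq:iso}
\big\|\one_\Omega(G_T(z)-M)_{\bx\by}\big\|_p\le Cn^{-1/2}\sqrt{\Im M_{\bx\bx}\Im M_{\by\by}}.
\end{equation}
\end{lemma}

\begin{proof}
Assume $n\ge n_0$ and follow the characteristic with $\omega=\omega_T(z)$. Put
\[
n_t=Nvy_t\ge n,\qquad Z=y_tY,\qquad\epsilon_t=\frac{\sqrt{n_t}}{Ny_t^2},\qquad\tau=\inf\{t:|Z|\ge\sqrt{n_t}\},\qquad\Omega=\{\tau>T\}.
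\]
At $t=0$ we have $G=M$ and $Z=0$. By \eqref{eq:int}, $\int_0^T\epsilon_t\,\dd t\le2n^{-1/2}$. All differential inequalities below are for $t<\tau$, where
\begin{equation}\label{eq:P}
P:=\la|G|^2\ra=\frac{\Im m_A(\omega)}{y_t}+\frac{\Im Z}{Ny_t^2}\le\frac{3v}{y_t}.
\end{equation}

\emph{Step 1: damping.} Let $\sa$ and $q$ be as in Lemma~\ref{lem:id} for $B=G$, and set $\tilde Z=Z-\ii\sigma/2$. Using $\dot y_t=-\Im m_A(\omega)$, \eqref{eq:DG}, \eqref{eq:P} and Lemma~\ref{lem:id}, we find
\[
DZ=-\sa Z+\frac{Z\Im Z}{Ny_t^2}+\sigma y_t\la G^3\ra=-\sa\tilde Z+O(q+\epsilon_t|Z|),\qquad\QQ(Z,\bar Z)=\frac2\beta q.
\]
Let $\phi=(1+|\tilde Z|^2)^p$. Since $\Re\sa=2q$,
\begin{equation}\label{eq:Dphi}
D\phi\le-4pq\phi+Cq\phi^{1-1/(2p)}+C\epsilon_t\phi\le-3q\phi+Cq+C\epsilon_t\phi.
\end{equation}

\emph{Step 2: the jumps.} Let $t\le\frac14$. Then $y_t\ge v/2$, $q\le P\le6$ and $N^{-1/2}\|G\|\le2n^{-1/2}$. For $S_\alpha=\{c,d\}$ put
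\[
\nu_c=\|Ge_c\|,\qquad o_\alpha=|G_{cd}|+|G_{dc}|+y_t|(G^2)_{cd}|+y_t|(G^2)_{dc}|.
\]
Then $\sum_c\nu_c^2+\sum_\alpha o_\alpha^2\le CN$. The $(a,b)$ entries of $G$ and $y_tG^2$ are bounded by $\min(\nu_a,\nu_b)$. Let $G^s$ be the resolvent of $X_t+sE_\alpha$, where $|s|\le CN^{-1/2}$. Then $\|G^se_c\|\le2\nu_c$, and $Z$ changes by $O(1)$. Every term of an odd derivative of $Z$ contains an off-diagonal entry. Hence $|\partial_\alpha^3\phi|\le C\phi\,o_\alpha\nu_c\nu_d$, while $|\partial_\alpha^4\phi|\le C\phi\,\nu_c^2\nu_d^2$ along the whole jump. Taylor's formula in \eqref{eq:LJ} and Cauchy--Schwarz give $|L^J\phi|\le C\phi$. Together with \eqref{eq:Dphi} and Gr\"onwall's inequality, this shows that $\E\phi\le C$ at the time $\tau\wedge T\wedge\frac14$.

\emph{Step 3: the Lyapunov function.} Let $t\ge\frac14$. The integral of $q$ may be of order $\log(v/y_T)$, so \eqref{eq:Dphi} alone is not enough. Write $y=y_t$ and define
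\[
\sk=Ny^2q=\sum_i\frac{y^4}{|\lambda_i-\zeta_t|^4}=\frac12\big(y\Im\Tr G-y^2\Re\Tr G^2\big),
\]
where the $\lambda_i$ are the eigenvalues of $X_t$. To compute $D\sk$, write $\dot\zeta_t=-\la G\ra+Y/N$. The first and second derivatives of $\sk$ in $\zeta_t$ are $O(\sk/y)$ and $O(\sk/y^2)$. Hence the velocity $Y/N$ contributes $O(\epsilon_t\sk)$. So do the terms containing $\sigma$, which add up to $\frac\sigma{2N}\partial^2_{\Re\zeta_t}\sk$. Under the remaining terms, the derivatives of $y$, $\Tr G$ and $\Tr G^2$ are $-yP$, $0$ and $N\la G^2\ra^2$. Therefore
\[
D\sk=-\frac{Ny^2}2\Re\big(\sa^2\big)+O(\epsilon_t\sk)\ge-2q\sk-C\epsilon_t\sk.
\]
Also $\QQ(\sk,\sk)\le C\sk/(Ny^2)=Cq$. Put $\Lambda=n/(n+\sk)$. Since $q/(n+\sk)\le1/(Ny^2)\le\epsilon_t$,
\[
D\Lambda\le(2q+C\epsilon_t)\Lambda,\qquad|\QQ(\Lambda,\phi)|\le C\epsilon_t\Lambda\phi,\qquad q\Lambda\le\frac n{Ny^2}.
\]
Combining this with \eqref{eq:Dphi}, we arrive at
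\[
D(\Lambda\phi)\le C\epsilon_t\Lambda\phi+\frac{Cn}{Ny_t^2}.
\]
Set $\Lambda=1$ for $t\le\frac14$. By \eqref{eq:int} and Step 2, $\E\Lambda\phi\le C$ at the time $\tau\wedge T$.

If $\frac14<\tau\wedge T$, then $\sk\le Ny^2P\le3n_t$ at this time, by continuity of the paths. So on $\Omega$ we have $\Lambda\ge\frac14$ at time $T$. On $\Omega^c$ we have $\Lambda\phi\ge c(n/n_\tau)n_\tau^p\ge cn^p$ at time $\tau$. Thus $\P(\Omega^c)\le Cn^{-p}$ and $\E\one_\Omega|Z_T|^{2p}\le C$. As $p$ is arbitrary, $\E\min(|Z_T|,n)^{2p}\le C$. This last bound is trivial for $n<n_0$, so Lemma~\ref{lem:tail} gives the first claim.

\emph{Step 4: the isotropic bound.} Let $S_\bx=\sup_{t\le\tau\wedge T}\Im G_{\bx\bx}$ and $S=\sqrt{S_\bx S_\by}$, so that $\|G\bx\|\|G\by\|\le S/y_t$. By \eqref{eq:DG}, $|DG_{\bx\by}|\le C\epsilon_tS$. The Brownian coordinates contribute at most $CS^2/(Ny_t^2)$ per unit time to the quadratic variation.

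For the jumps, the resolvent identity gives $|G^s_{\bx c}|\le C\varrho_{cd}$ and $|G^s_{c\by}|\le C\varrho'_{cd}$, where
\[
\varrho_{cd}=|G_{\bx c}|+N^{-1/2}\nu_c|G_{\bx d}|,\qquad\varrho'_{cd}=|G_{c\by}|+N^{-1/2}\nu_c|G_{d\by}|.
\]
It follows that
\[
|\partial_sG^s_{\bx\by}|\le C(\varrho_{cd}\varrho'_{dc}+\varrho_{dc}\varrho'_{cd}),\qquad|\partial_s^3G^s_{\bx\by}|\le C(\varrho_{cd}\nu_d+\varrho_{dc}\nu_c)(\varrho'_{cd}\nu_d+\varrho'_{dc}\nu_c).
\]
From $\sum_c\nu_c^2\le6N$ we get $\sum_{c,d}(\varrho_{cd}\varrho'_{dc})^2\le C\|G\bx\|^2\|G\by\|^2$ and $\sum_{c,d}(\varrho_{cd}\nu_d)^2\le CN\|G\bx\|^2$, and similarly for $\varrho'$. Hence $|L^JG_{\bx\by}|\le Cn^{-1/2}S$, and the jumps add at most $CS^2/n$ to the predictable quadratic variation. Each jump has size at most $Cn^{-1/2}S$.

For a martingale $\mathcal M$ started at zero, the Burkholder--Rosenthal inequality bounds $\|\sup|\mathcal M|\|_p$ by $C\|\la\mathcal M\ra^{1/2}\|_p+C\|\sup|\Delta\mathcal M|\|_p$. With \eqref{eq:int} this yields
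\[
\Big\|\sup_{t\le\tau\wedge T}|(G-M)_{\bx\by}|\Big\|_p\le Cn^{-1/2}\|S_\bx\|_p^{1/2}\|S_\by\|_p^{1/2}.
\]
Taking $\bx=\by$ and $n_0$ large gives $\|S_\bx\|_p\le2\Im M_{\bx\bx}$, and \eqref{eq:iso} follows.
\end{proof}

\subsection{Characteristic function}

\begin{lemma}\label{lem:flowclt}
Proposition~\ref{prop:res} holds for $\tilde H$.
\end{lemma}

\begin{proof}
Let $n=n(z_0)$, and let $v$ and $y_t$ refer to the characteristic ending at $z_0$. Put $\omega^j=\omega(z^j)$, $\zeta^j_t=\zeta_t(\omega^j)$ and
\[
\ell_t[h]=\eta_0\sum_jc_j\frac{\zeta_t'(\omega^j)}{\zeta_1'(\omega^j)}h(\zeta^j_t),\qquad U_t=\ell_t[Y_t].
\]
Then $U_t$ is real, $U_0=0$ and $\ell_1=\ell$. By the chain rule, $\ell_t'[h\circ\omega_t]$ does not depend on $t$.

The map $z\mapsto\zeta_t(\omega(z))=z+(1-t)m(z)$ preserves $\C^+$. By the Schwarz--Pick lemma, the points $\zeta_t^j$ are therefore, up to reflection, at bounded hyperbolic distance from $\zeta_t(\omega(z_0))$. By \eqref{eq:zeta} the coefficients of $\ell_t$ are $O(y_t)$. Up to reflection, the circles of $\ell_t$ lie in $\DD_t$, and $n_t\ge cn$ on them. Lemma~\ref{lem:flow} gives $\|Y_t\|_p\le C/y_t$ there. By Cauchy's formula, the $k$-th derivative of $Y_t$ is $O(y_t^{-k-1})$ in $L^p$, uniformly on the discs of half the radius.

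\emph{The Gaussian part.} We have $\partial_t\zeta_t'=-\zeta_t'\,m_t'(\zeta_t)$. Hence \eqref{eq:DG} gives
\[
DU_t=\ell_t\big[N^{-1}Y_tY_t'+\sigma\la G_t^3\ra\big],\qquad\QQ(U_t,U_t)=\frac2\beta(\ell_t\otimes\ell_t)\Big[\partial_z\partial_w\frac{\la G_t(z)\ra-\la G_t(w)\ra}{z-w}\Big].
\]
In both expressions we drop $Y_tY_t'$ and replace $\la G_t\ra$ by $m_t$. For nearby points the divided difference is estimated through the third derivative of $Y_t$. The error in $L^1$ is $O(1/(Ny_t^2))$, whose integral is $O(1/n)$. Thus, up to this error, $De^{\ii U_t}=a(t)e^{\ii U_t}$ with
\[
a(t)=\frac{\ii\sigma}2\ell_t[m_t'']-\frac1\beta(\ell_t\otimes\ell_t)\Big[\partial_z\partial_w\frac{m_t(z)-m_t(w)}{z-w}\Big].
\]
The last bracket, paired with $\ell_t\otimes\ell_t$, is the integral of the square of a real function against the measure of $m_t$. So $\Re a\le0$. Along characteristics,
\[
m_t'(\zeta_t)=\frac{m_A'}{1-tm_A'},\qquad\frac{m_t(\zeta_t^j)-m_t(\zeta^k_t)}{\zeta_t^j-\zeta_t^k}=\frac{I(z^j,z^k)}{1-tI(z^j,z^k)}.
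\]
Integrating in $t$, we see that $\int_0^1a\,\dd t$ is the contribution of the logarithms in \eqref{eq:K} and \eqref{eq:b} to $\ii\ell[b]-\frac12(\ell\otimes\ell)[K]$.

\emph{The jump part.} Let $t\le\frac14$. On the circles of $\ell_t$ we have $\|G_t\|\le C/v$, and $P=\la|G_t|^2\ra$ is bounded in every $L^p$. The norms $\|G_te_c\|$ at different points of the circles are comparable. We expand \eqref{eq:LJ} for $e^{\ii U_t}$ to fourth order and apply Lemma~\ref{lem:taylor}. The fifth order remainder and the omitted monomials are bounded by $C(1+P^2)/(\sqrt Nv)$, which is $O(n^{-1/2})$ in $L^1$. Hence
\begin{equation}\label{eq:LJU}
e^{-\ii U_t}L^Je^{\ii U_t}=4\sum_{\alpha\text{ off-diag.}}\Big(\frac{\E\xi_\alpha^3}{N^{3/2}}\Theta^{(3)}_\alpha[G_t]+\frac{\tilde\kappa_\alpha}{N^2}\Theta_\alpha[G_t]\Big)+o(1)\quad\text{in }L^1,
\end{equation}
where the $\Theta$'s are formed with $\ell_t$.

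We claim that $G_t$ may be replaced by $M_t$ in \eqref{eq:LJU}. For $z$ on the circles, deterministic $B$ and every $p$,
\begin{equation}\label{eq:avg}
\Big\|\frac1N\sum_c|(G_t-M_t)_{cc}|^2\Big\|_p=o(1),\qquad\big\|\Tr B(G_t-M_t)\big\|_p=o\big(\sqrt N\|B\|_\hs\big).
\end{equation}
On $\Omega^c$ this follows from the moment bounds on $P$ and H\"older's inequality. On $\Omega$ we use \eqref{eq:iso}, whose right side is at most $Cn^{-1/2}\|M_t\bx\|\|\by\|$. This gives the first bound directly. For the second, take a singular value decomposition $B=\sum_ks_k\by_k\bx_k^*$ and note that $\sum_ks_k\|M_t\bx_k\|\le\|B\|_\hs\|M_t\|_\hs$.

By the first bound in \eqref{eq:avg} and Cauchy--Schwarz, we can replace every $d_\alpha[G_t]$ in \eqref{eq:LJU} by $d_\alpha[M_t]$. The second bound, with $B=\sum_\alpha\E\xi_\alpha^3\,d_\alpha[M_t]E_\alpha$ and $\|B\|_\hs\le CN$, then replaces $t_\alpha[G_t]$. This proves the claim. The resulting sum is bounded and independent of $t$, and its integral over $[0,\frac14]$ is \eqref{eq:nonG} for $\tilde H$.

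We have obtained a linear differential equation for $\E e^{\ii U_t}$. The real part of its coefficient is bounded above, and its source term has integral $o(1)$. Solving it proves the lemma.
\end{proof}

\section{Proof of Theorem \ref{thm:ll} and Proposition \ref{prop:res}}\label{sec:comp}

\subsection{Weighted norms}
Fix $z=E+\ii\eta$ with $n=n(z)$ sufficiently large, an integer $p\ge1$ and $\varepsilon\in(0,1]$. Write $v=\Im\omega(z)$ and $Z=\eta Y(z)$, and define
\[
r_a=\|Me_a\|,\quad\pp_a=\frac{r_a^2}N,\quad\pp_\alpha=\prod_{c\in S_\alpha}\pp_c,\quad u_{ab}=\frac{G_{ab}}{\sqrt{r_ar_b}},\quad R_{ab}=\frac{(G-M)_{ab}}{\sqrt{r_ar_b}}.
\]
Then $r_a\le1/v$, $\sum_a\pp_a\le1$, $\sum_\alpha\pp_\alpha\le2$, $\pp_\alpha\le1/n$ and $|u_{ab}-R_{ab}|\le1$. The Ward identity gives
\begin{equation}\label{eq:ward}
\sum_b\pp_b\big(|u_{ab}|^2+|u_{ba}|^2\big)\le\frac{2|u_{aa}|}n.
\end{equation}
We rescale the coordinates accordingly. For $S_\alpha=\{c,d\}$, with $c=d$ allowed, let $X(h)=X+hE_\alpha/\sqrt{r_cr_d}$. Then $\partial_hu=-uE_\alpha u$. In these units the $\alpha$-coordinate of $H$ is $h_\alpha=\pp_\alpha^{1/k_\alpha}\xi_\alpha$.

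Define
\[
\|R\|_*=\Big(\sum_a\pp_a|R_{aa}|^{16}\Big)^{1/16}+\Big(\sum_{a,b}\pp_a\pp_b|R_{ab}|^{32}\Big)^{1/32},\qquad\phi_r(x)=\sum_{k=1}^{2p}n^{k-2p}\Big(|x|-\frac{k\varepsilon}{2p}\Big)_+^r,
\]
and
\[
\Xi=\sum_a\pp_a\phi_{16}(R_{aa})+\sum_{a,b}\pp_a\pp_b\phi_{32}(R_{ab}).
\]
For $r\in\{16,32\}$ and $j\le5$ we have $\phi_r(x)\ge(|x|-\varepsilon)_+^r$ and $|\nabla^j\phi_r(x)|\le C(1+|x|)^{r-j}$. Comparing the $k$-th summand with the $(k-1)$-th, we also get
\begin{equation}\label{eq:nest}
|\nabla^j\phi_r(x+x')|\le Cn\big(\phi_r(x)+n^{-2p}\big)\qquad\text{for }|x'|\le\frac\varepsilon{4p}.
\end{equation}
The loss $n$ in \eqref{eq:nest} will be paid for by \eqref{eq:ward}.

Call an entry $u_{ab}$ \emph{large} if $|u_{ab}|\ge3$. In that case $|u_{ab}|^r\le3^r\phi_r(R_{ab})$. For a given $\alpha$ put
\[
\chi_a=\max_{c\in S_\alpha}\max(|u_{ac}|,|u_{ca}|),\quad\rho_\alpha=\sum_{a:\,\chi_a\ge3}\pp_a\chi_a^{32},\quad\gamma_\alpha=1+\max_{a,b\in S_\alpha}|u_{ab}|+\Big(\sum_a\pp_a\chi_a^{32}\Big)^{1/16}.
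\]
Then $\sum_\alpha\pp_\alpha\rho_\alpha\le C\Xi$. We call $\alpha$ \emph{regular} if $\rho_\alpha\le1$ and no $u_{ab}$ with $a,b\in S_\alpha$ is large. For regular $\alpha$, $\gamma_\alpha$ is bounded by an absolute constant.

\begin{lemma}\label{lem:det}
There is $\delta=\delta(p,\varepsilon)>0$ such that the following holds for every Hermitian $X$ with $\Xi\le2$.
\begin{enumerate}
\item We have $\sum_{\alpha\text{ irregular}}\pp_\alpha\gamma_\alpha^{16}\le C\Xi$. In particular $\gamma_\alpha\le C\pp_\alpha^{-1/16}$ for all $\alpha$.
\item For $|h|\le1/(8\gamma_\alpha)$ and $1\le j\le5$, the $j$-th derivatives in $h$ of $\Xi$ and of $\eta Y(z')$ at $X(h)$ are $O(\gamma_\alpha^j)$. Here $z'$ or $\bar z'$ is any point at bounded hyperbolic distance from $z$.
\item Let $D_\alpha=\max_{1\le j\le4}\sup_{|h|\le2\delta}|\partial_h^j\Xi(X(h))|$. Then $\sum_{\alpha\text{ regular}}\pp_\alpha D_\alpha\le C(\Xi+n^{-2p})$.
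\end{enumerate}
\end{lemma}

\begin{proof}
For irregular $\alpha$, $\gamma_\alpha^{16}$ is bounded by a constant times the sum of $\rho_\alpha$ and the sixteenth powers of the large entries $u_{ab}$, $a,b\in S_\alpha$. Summing over $\alpha$ gives (1).

Let $u_S$ be the block of $u$ on $S_\alpha$. Then $u(h)=u-uT(h)u$, where $T(h)=hE_\alpha(1+hu_SE_\alpha)^{-1}$ is supported on $S_\alpha$. For complex $|h|\le1/(4\gamma_\alpha)$ it is analytic and $\|T(h)\|\le2|h|$. For $|h|\le1/(8\gamma_\alpha)$ we deduce that
\begin{equation}\label{eq:du}
|\partial_h^ju_{ab}(h)|\le C\gamma_\alpha^{j-1}\chi_a\chi_b,\qquad\|\partial_h^jR(h)\|_*\le C\gamma_\alpha^j.
\end{equation}
Since $\Xi\le2$ implies $\|R\|_*\le C$, H\"older's inequality gives (2) for $\Xi$. The block of $u(h)$ on $S_\alpha$ is $O(\gamma_\alpha)$. For any Hermitian matrix, the resolvent and Ward identities give
\begin{equation}\label{eq:near}
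|G_{ab}(z')-G_{ab}(z)|+\eta|(G(z')^2)_{ab}|\le C\sqrt{\Im G_{aa}(z)\Im G_{bb}(z)}.
\end{equation}
This proves (2) for $\eta Y(z')$.

For (3), take $\delta$ so small that $2\delta\le1/(8\gamma_\alpha)$ for all regular $\alpha$. Call a term $(a,b)$ of $\Xi$ \emph{tame} for $\alpha$ if $\chi_a,\chi_b<3$ and neither $u_{aa}$ nor $u_{bb}$ is large. For a tame term, $R_{ab}$ moves by $O(\delta)$, which is at most $\varepsilon/(4p)$ for small $\delta$. By \eqref{eq:nest} and \eqref{eq:du},
\[
|\partial_h^j\phi_r(R_{ab}(h))|\le Cn\big(\phi_r(R_{ab})+n^{-2p}\big)\chi_a\chi_b.
\]
By \eqref{eq:ward} and Cauchy--Schwarz, $\sum_\alpha\pp_\alpha\chi_a\chi_b\le C/n$ whenever $u_{aa}$ and $u_{bb}$ are not large. So the tame terms contribute $O(\Xi+n^{-2p})$.

For the other terms we use $|\partial_h^j\phi_r(R_{ab}(h))|\le C(1+|u_{ab}|+\chi_a\chi_b)^r$, with $r=16$ in the first sum of $\Xi$ and $r=32$ in the second. For fixed $\alpha$, the total weight of these terms is $O(\Xi+\rho_\alpha)$. Splitting each of $|u_{ab}|,\chi_a,\chi_b$ according to whether it is at least $3$, we bound their sum by $C(\Xi+\rho_\alpha+\rho_\alpha^2)$. Since $\rho_\alpha\le1$ and $\sum_\alpha\pp_\alpha\rho_\alpha\le C\Xi$, this proves (3).
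\end{proof}

\subsection{Interpolation}
Let $\tilde h_\alpha$ be the rescaled coordinate of $\tilde H$, replaced by $0$ if its modulus exceeds $\pp_\alpha^{1/8}$. All moments of $\tilde\xi_\alpha$ are bounded. So this truncation changes $\tilde H$ with probability $O(n^{-k})$ for every $k$, and it changes each of the first four moments by $O(\pp_\alpha^2)$. Let $\hat h_\alpha$ be either $h_\alpha$ or $h_\alpha\one(|h_\alpha|\le\delta)$. In both cases
\begin{equation}\label{eq:match}
|\E\hat h_\alpha^j-\E\tilde h_\alpha^j|\le C\pp_\alpha\quad(1\le j<k_\alpha),\qquad\E|\hat h_\alpha|^{k_\alpha}+\E|\tilde h_\alpha|^{k_\alpha}\le C\pp_\alpha.
\end{equation}

For $\theta\in[0,1]$, let $X^\theta-A$ have independent coordinates, equal to $\hat h_\alpha$ with probability $\theta$ and to $\tilde h_\alpha$ otherwise. Let $X^{\theta,\alpha}$ be $X^\theta$ with this coordinate set to zero. For bounded $\Phi$,
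\[
\frac{\dd}{\dd\theta}\E\Phi(X^\theta)=\sum_\alpha\E\Delta_\alpha,\qquad\Delta_\alpha=\E_{\hat h_\alpha}\Phi\big(X^{\theta,\alpha}(\hat h_\alpha)\big)-\E_{\tilde h_\alpha}\Phi\big(X^{\theta,\alpha}(\tilde h_\alpha)\big).
\]
The variable $\Delta_\alpha$ depends only on $X^{\theta,\alpha}$. Let $\mathcal T_\alpha$ be the event that the $\alpha$-coordinate of $X^\theta-A$ has modulus at most $\pp_\alpha^{1/8}$. It is independent of $X^{\theta,\alpha}$ and has probability $1-O(\pp_\alpha^{1/2})$. Therefore
\begin{equation}\label{eq:T}
\E\Delta_\alpha=\E[\Delta_\alpha\,|\,\mathcal T_\alpha].
\end{equation}
From now on $\Xi$, $\gamma_\alpha$, $D_\alpha$ and regularity refer to $X^\theta$.

\begin{lemma}\label{lem:one}
Let $\Phi=1-\psi(\Xi)\Psi$. Here $\psi\ge0$ is of class $C^5$ and vanishes on $[1,\infty)$, and $\Psi\ge0$ is a bounded function, with bounded derivatives up to order five, of finitely many $\eta Y(z')$ as in Lemma~\ref{lem:det}(2). Then on $\mathcal T_\alpha$,
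\[
\Delta_\alpha\le C\pp_\alpha\gamma_\alpha^4\,\one(\Xi\le2).
\]
\end{lemma}

\begin{proof}
Suppose first that $\Xi(X^{\theta,\alpha}(h))\ge1$ for all $|h|\le\pp_\alpha^{1/8}$. Then the second expectation in $\Delta_\alpha$ equals $1$, and $\Delta_\alpha\le0$ because $\Phi\le1$.

Otherwise $\Xi<1$ at some point of this interval. By Lemma~\ref{lem:det}(1), $\gamma_\alpha\pp_\alpha^{1/8}\le Cn^{-1/16}$ at that point. By Lemma~\ref{lem:det}(2), $\Xi\le2$ on the whole interval, in particular at $X^\theta$. Now apply Lemma~\ref{lem:det} at $X^\theta$. It shows that the $j$-th derivative of $h\mapsto\Phi(X^{\theta,\alpha}(h))$ is $O(\gamma_\alpha^j)$ for $|h|\le1/(16\gamma_\alpha)$. Since $\Phi$ is bounded, it differs from its Taylor polynomial of degree $k_\alpha-1$ at $0$ by $O((\gamma_\alpha|h|)^{k_\alpha})$ for all real $h$. We conclude by \eqref{eq:match}.
\end{proof}

The estimate is one-sided because a large value of $\hat h_\alpha$ can take a matrix with large $\Xi$ to one with small $\Xi$. We do not control this event, but it can only decrease $\Phi$.

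\subsection{Proof of Theorem \ref{thm:ll}}
Take $\hat h_\alpha=h_\alpha\one(|h_\alpha|\le\delta)$ and
\[
\Phi=1-(1-\Xi)_+^6(1-\varphi),\qquad\varphi=\frac{(1+|Z|^2)^p}{n^{2p}+(1+|Z|^2)^p}.
\]
The derivatives of $\varphi$ in $Z$ are $O(\varphi)$. Moreover $\varphi\ge n^{-2p}/2$ and
\[
\max\big(\varphi,\min(\Xi,1)\big)\le\Phi\le\varphi+6\Xi.
\]

Suppose that $\mathcal T_\alpha$ holds, $\Xi\le2$ and $\alpha$ is regular. Both $\hat h_\alpha$ and $\tilde h_\alpha$ lie in $[-\delta,\delta]$. On this interval each term in a derivative of $\Phi$ contains a derivative of $\Xi$ or of $\varphi$. Taylor's formula and \eqref{eq:match} therefore give $\Delta_\alpha\le C\pp_\alpha(D_\alpha+\varphi)$. In all other cases we use Lemma~\ref{lem:one}. By \eqref{eq:T} and Lemma~\ref{lem:det}(1) and (3),
\[
\frac{\dd}{\dd\theta}\E\Phi(X^\theta)\le C\,\E\big[(\Xi+n^{-2p}+\varphi)\one(\Xi\le2)\big]\le C\,\E\Phi(X^\theta).
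\]

For $\tilde H$, \eqref{eq:iso} gives $\|\one_\Omega R_{ab}\|_k\le Cn^{-1/2}$ for every fixed $k$, because $\Im M_{aa}=vr_a^2\le r_a$. Also $\phi_r(x)\le C|x|^k$ for $k\ge r$. So Lemma~\ref{lem:flow} yields $\E\Phi(X^0)\le Cn^{-2p}$. By Gr\"onwall's inequality, $\E\Phi(X^1)\le Cn^{-2p}$. Since $\|R\|_*\le2\varepsilon+\Xi^{1/16}+\Xi^{1/32}$, the matrix $X^1$ satisfies
\begin{equation}\label{eq:trunc}
\E\min(|Z|,n)^{2p}\le C,\qquad\P(\|R\|_*>4\varepsilon)\le Cn^{-2p}.
\end{equation}

The matrix $X-X^1$ has rank at most $2\mathcal R$, where $\mathcal R=\#\{\alpha:|h_\alpha|>\delta\}$. This is a sum of independent Bernoulli variables with $\E\mathcal R\le C\sum_\alpha\pp_\alpha\le C$, so all its moments are bounded. By interlacing, the values of $Z$ for $X$ and $X^1$ differ by at most $2\pi\mathcal R$. Hence the first bound in \eqref{eq:trunc} holds for $X$. It is trivial for bounded $n$, and Lemma~\ref{lem:tail} with $t=1$ completes the proof.\qed

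\medskip
Under Assumption~\ref{ass}(3) we even have $\E\mathcal R\to0$ as $n\to\infty$, for each fixed $\delta$. Since $\varepsilon$ is arbitrary, \eqref{eq:trunc} then shows that for $X$ itself
\begin{equation}\label{eq:R0}
\|R\|_*\to0\quad\text{in probability as }n\to\infty.
\end{equation}
This holds uniformly in $N$, $A$ and $z$, and in all Wigner matrices with a common modulus of uniform integrability.

\subsection{Proof of Proposition \ref{prop:res}}
Take $z=z_0$, $p=\varepsilon=1$ and $\hat h_\alpha=h_\alpha$. With probability $1-o(1)$, $X^\theta-A$ coincides with an entrywise mixture of $H$ and $\tilde H$. This mixture satisfies Assumption~\ref{ass} uniformly in $\theta$. So \eqref{eq:R0} applies to $X^\theta$, at $z_0$ and at each point of $\C^+$ on the circles of $\ell$. By Harnack's inequality the weights $r_a$ at all these points are comparable. In particular $\Xi\to0$ in probability.

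Put
\[
\Lambda_\alpha=(\kappa_\alpha-\tilde\kappa_\alpha)N^{-k_\alpha/2}\Theta_\alpha[M]=O(\pp_\alpha),\qquad\Lambda=\sum_\alpha\Lambda_\alpha.
\]
By Lemma~\ref{lem:flowclt} and \eqref{eq:nonG}, it suffices to prove that
\begin{equation}\label{eq:goal}
\E e^{\ii\ell[Y]}\big|_{X^1}=e^\Lambda\,\E e^{\ii\ell[Y]}\big|_{X^0}+o(1).
\end{equation}
Let $\vartheta\in\{\pm1,\pm\ii\}$ and $\vartheta_\theta=c\,\vartheta e^{(1-\theta)\Lambda}$, with $c>0$ so small that $|\vartheta_\theta|\le1$. Choose a smooth $\psi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$, and set
\[
\Phi_\theta=1-\psi(\Xi)\big(1-\Re\vartheta_\theta e^{\ii\ell[Y]}\big).
\]

Suppose that $\mathcal T_\alpha$ holds, $\Xi<\frac14$ and $\alpha$ is regular. After decreasing $\delta$, we have $\psi(\Xi)=1$ at $X^{\theta,\alpha}(h)$ for all $|h|\le\delta$. Then $\Phi_\theta$ differs from its Taylor polynomial of degree $k_\alpha$ by $O(|h|^{k_\alpha}\min(1,|h|))$ for all real $h$. By Assumption~\ref{ass}(3), the expectation of this error is $o(\pp_\alpha)$, uniformly in $\alpha$. The moments of $h_\alpha$ and $\tilde h_\alpha$ of order less than $k_\alpha$ agree up to $O(\pp_\alpha^2)$. Those of order $k_\alpha$ differ by $(\kappa_\alpha-\tilde\kappa_\alpha)\pp_\alpha+O(\pp_\alpha^2)$. Moving the base point of the top Taylor coefficient from $X^{\theta,\alpha}$ to $X^\theta$ changes it by $O(\pp_\alpha^{1/8})$. Lemma~\ref{lem:taylor} and \eqref{eq:near} now give
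\[
\Delta_\alpha=\Re\big(\Lambda_\alpha\vartheta_\theta e^{\ii\ell[Y]}\big)+O(\pp_\alpha\mathcal E_\alpha)+o(\pp_\alpha).
\]
Here $\mathcal E_\alpha$ is the average over the circles of $\ell$ of
\[
\min\Big(1,\ \sum_{c\in S_\alpha}\frac{|(G-M)_{cc}|}{r_c}+\sum_{c\ne d\in S_\alpha}\frac{|G_{cd}|}{\sqrt{r_cr_d}}\Big).
\]
By \eqref{eq:R0} and \eqref{eq:ward} at the points of the circles, $\E\sum_\alpha\pp_\alpha\mathcal E_\alpha\to0$.

In all other cases we use Lemma~\ref{lem:one}. By Lemma~\ref{lem:det}(1), and since $\Lambda_\alpha=O(\pp_\alpha)$, these cases add an error of at most $C\,\E\min(\Xi,1)=o(1)$. Removing the conditioning \eqref{eq:T} from the main term costs $O(\sum_\alpha\pp_\alpha^{3/2})=o(1)$. Hence
\[
\sum_\alpha\E\Delta_\alpha\le\E\Re\big(\Lambda\vartheta_\theta e^{\ii\ell[Y]}\big)+o(1).
\]
The explicit dependence of $\Phi_\theta$ on $\theta$ cancels the main term up to $o(1)$. Thus $\E\Phi_1(X^1)\le\E\Phi_0(X^0)+o(1)$. Since $\psi(\Xi)\to1$ in probability, the four choices of $\vartheta$ give \eqref{eq:goal}.\qed

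\section{Proof of Theorem \ref{thm:bulk} and Theorem \ref{thm:sing}}\label{sec:limits}

We have $1-I(z,w)=(z-w)/(\omega(z)-\omega(w))$ and $1-I(z,z)=1/\omega'(z)$. After the rescaling $z=E_0+\eta_0w$, the logarithmic parts of $b$ and $K$ therefore become $b_{\varpi_N}$ and $K_{\varpi_N}$.

Let $v=\Im\omega(z)$, and let $\sa,q$ be as in Lemma~\ref{lem:id} for $B=M$. Then $1/\omega'=\eta/v+\sa$ and $\Re\sa=2q$, so that
\begin{equation}\label{eq:stab}
\frac1{|\omega'|}\ge\frac\eta v+2v^2\la|M|^4\ra,\qquad\Big|\frac{\omega''}{\omega'}\Big|=2|\omega'|^2|\la M^3\ra|\le\frac{3|\omega'|}v.
\end{equation}
The second bound uses $v|\la M^3\ra|\le\frac32|\sa|\le\frac32|\omega'|^{-1}$. Since $M'=\omega'M^2$, Cauchy--Schwarz and the first bound give
\[
\eta|\partial_z\Gamma(z,w)|\le C\eta|\omega'|\la|M|^4\ra^{1/2}\le C\sqrt{\eta/v}.
\]
If $\eta_0/\Im\omega(z_0)\to0$, the rescaled contributions of $\Gamma$ thus tend to zero pointwise, by Harnack's inequality and Cauchy's estimate in $w$. By \eqref{eq:Kbound} and dominated convergence, it remains to find the pointwise limits of $b_{\varpi_N}$ and $K_{\varpi_N}$.

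\subsection{In the bulk}
Let $\varpi_N\to\ii$. Since $\Im\varpi_N(w)\ge\eta_0\Im w/\Im\omega(z_0)$ for all $w\in\C^+$, we have $\eta_0/\Im\omega(z_0)\to0$. By \eqref{eq:stab}, $|\varpi_N''/\varpi_N'|\le3|\varpi_N'|/\Im\varpi_N\to0$ locally uniformly. Hence $b_{\varpi_N}\to0$ and $(\varpi_N(w)-\ii)/\varpi_N'(\ii)\to w-\ii$. It follows that $K_{\varpi_N}(w,\tilde w)$ tends to $0$ for points in the same half-plane, and to $-\frac2\beta(w-\tilde w)^{-2}$ otherwise.

For $w,\tilde w\in\C^+$ we have $-(w-\bar{\tilde w})^{-2}=\int_0^\infty\xi e^{\ii\xi(w-\bar{\tilde w})}\,\dd\xi$. So
\[
V(f)\to\frac1\beta\int_0^\infty\xi\,\Big|\int\Im w\,e^{\ii\xi w}\,\dd\nu_g(w)\Big|^2\dd\xi=\frac1{\beta\pi}\int_\R|\xi||\hat g(\xi)|^2\,\dd\xi,
\]
where the last step uses $g(x)=\ell_g[(x-\cdot)^{-1}]$.

Finally, \eqref{eq:stab} gives $1/|\omega'|\ge2v^2\la|M|^2\ra^2=2(\Im m)^2$. Since $|m|\le1$, the function $(\Im m)^3$ is therefore Lipschitz on $\C^+$ with an absolute constant. If $\rho(E_0)\ge c$ and $\eta_0\to0$, then $\Im m(z_0)\ge c$ for large $N$. Hence $n(z_0)\ge cN\eta_0$ and $|\varpi_N'(\ii)|\le\eta_0/(2(\Im m(z_0))^3)\to0$. No limit point of $\varpi_N$ can then be injective, so $\varpi_N\to\ii$. This proves Theorem~\ref{thm:bulk}.

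\subsection{At singular points}
If $\varpi$ is injective, then $b_{\varpi_N}\to b_\varpi$ and $K_{\varpi_N}\to K_\varpi$, which gives the first claim of Theorem~\ref{thm:sing}. For $\varpi=c_1+c_2w^\gamma$ we have $b_\varpi(w)=\sigma\frac{1-\gamma}2(0-w)^{-1}$, and $\ell_g[(0-\cdot)^{-1}]=g(0)$.

To realize $\gamma\in(\frac13,1)$, put $s=1/\gamma$. Let $\mu$ be the probability measure with density proportional to $|x|^s$ on $\{x^2\le(s+1)/(s-1)\}$, so that $\int x^{-2}\,\dd\mu=1$. Let the diagonal entries of $A$ be the $(j-\frac12)/N$-quantiles of $\mu$, and let $E_0=0$. By symmetry $m_A(\ii v)$ is purely imaginary. As $v\to0$,
\[
v-\Im m_A(\ii v)=v^3\int\frac{\dd\mu(x)}{x^2(x^2+v^2)}+O\Big(\frac1{Nv}\Big)=c'v^s(1+o(1))+O\Big(\frac1{Nv}\Big),
\]
with $c'>0$ because $1<s<3$. Let $\eta_0\to0$ and $N\eta_0^{1+\gamma}\to\infty$. The intermediate value theorem and the uniqueness of $\omega$ give $\omega(\ii t\eta_0)=\ii(t\eta_0/c')^\gamma(1+o(1))$ for each $t>0$. Hence $n(z_0)\to\infty$ and $\eta_0/\Im\omega(z_0)\to0$. By Vitali's theorem, $\varpi_N(w)\to\ii(-\ii w)^\gamma$. This proves Theorem~\ref{thm:sing}.

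\appendix
\section{Proof of Proposition \ref{prop:sharp}}

In (1) we have $\NN(f)\ge-N\int f\rho\,\dd x\ge-Cn(z_0)$. So every limit law is bounded from below.

For (2), let $\beta=1$, $H_{cc}=0$ and $H_{cd}=\pm N^{-1/2}$ with equal probabilities. Put
\[
L=N^{-1/2}\log^2N,\qquad A=\operatorname{diag}(L,2L,\dots,NL),\qquad E_0=0,\qquad\eta_0=NL,\qquad r=\tfrac18N^{-1/2}.
\]
Then $n(z_0)\ge N\eta_0^2\to\infty$. On the circle $|z-jL|=r$ we have $\sum_{c\ne j}|cL-z|^{-1}\le C\sqrt N/\log N$, and hence
\[
\big\|(A-z)^{-1/2}H(A-z)^{-1/2}\big\|_\hs^2=\frac1N\sum_{c\ne d}\frac1{|cL-z||dL-z|}\le\frac C{\log N}.
\]
For large $N$, $A+tH-z$ is thus invertible on these circles for all $t\in[0,1]$. So $X$ has exactly one eigenvalue within distance $r$ of each $jL$.

On the other hand, if $v=\pi\rho(E)>0$, then $1=\la|M(E+\ii0)|^2\ra\le(Nv^2)^{-1}+C(NL^2)^{-1}$. Therefore $\rho\le\frac12N^{-1/2}$ for large $N$. Let $0\le\chi\le1$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $f_N(x)=\sum_j\chi((x-jL)/r)$. Then $\NN(f_N)\ge N-N/4$. The function $g_N(x)=f_N(\eta_0x)$ is supported in $[0,2]$ and satisfies $\|g_N\|_{C^s}\le C(N\log^2N)^s$.

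Let $g=\sum_kN_k^{-1}(\log N_k)\,g_{N_k}$, where $N_k$ increases sufficiently fast. Then $g\in C^s$ for every $s<1$. Being compactly supported, $g$ also lies in $H^s$ for every $s<1$. For $N=N_k$, the $k$-th term contributes at least $\frac34\log N_k$ to $\NN(f)$, and the later terms contribute $O(1)$. By \eqref{eq:rep} and Theorem~\ref{thm:ll}, the $L^1$ norm of the contribution of the earlier terms is bounded in terms of $N_1,\dots,N_{k-1}$ alone. It is therefore $o(\log N_k)$, and $\NN(f)\to\infty$ in probability along $N_k$.\qed

\end{document}
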